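\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\Good}{\operatorname{Good}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Visit}{\mathsf{Visit}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Counting and sampling under the asymmetric local lemma]
{Counting and sampling under the asymmetric local lemma,
without squaring the dependency graph}
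\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cC$ be a family of constraints on independent random variables, with
dependency graph $G$, in which constraint $a$ has $k_a$ variables and is violated
with probability $p_a$. We give an FPRAS for the probability that no constraint is
violated, and an approximate sampler for the conditioned distribution, whenever
the numbers $(2^{k_a}p_a)^{1/2}$, or the numbers $k_a^2p_a^{1/3}$, satisfy the
asymmetric Lov\'asz Local Lemma on $G$ with a constant factor to spare. The
exponent $1/2$ is best possible. The known asymmetric criteria are imposed on
$G^2$. They do not allow a long constraint to meet many short ones, which is what
happens in the classical applications of the lemma.

The first condition is a special case of a percolation criterion for two
independent assignments. This criterion also gives polynomial-time counting and
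sampling, for every fixed maximum degree $\Delta$, of acyclic edge colorings with
$O(\Delta)$ colors and of nonrepetitive colorings with $O(\Delta^2)$ colors. Up to
constants, these are the bounds that the local lemma gives for existence. The
second condition comes from a reversible version of the Moser--Tardos algorithm,
which we show has a constant spectral gap.
\end{abstract}
\maketitle

\section{Introduction}

Let $V$ be a set of $n$ independent variables. Variable $v$ has a law $\nu_v$ of
full support on a finite set $\Omega_v$. We write $(\Omega,\nu)$ for the product
space and $(\Omega_U,\nu_U)$ for the product over $U\subseteq V$. Let $\cC$ be a
family of $m$ constraints. Constraint $a$ depends on a set $\vbl(a)$ of $k_a\ge1$
variables and is violated with probability $p_a$. Two constraints are adjacent in
the dependency graph $G$ if they have a variable in common, and $N(\cdot)$ and
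$N[\cdot]$ denote open and closed neighborhoods in $G$. We write $a\ni v$ for
$v\in\vbl(a)$, and say that $a$ \emph{meets} $U$ if $\vbl(a)\cap U\neq\emptyset$.

By the asymmetric Lov\'asz Local Lemma (LLL) \cite{EL}, a satisfying assignment
exists if
\begin{equation}\label{eq:LLL}
p_a\le x_a\prod_{b\in N(a)}(1-x_b)\qquad(a\in\cC)
\end{equation}
for some $x\in[0,1)^{\cC}$, and the algorithm of Moser and Tardos \cite{MT} then
finds one. The problem of counting and sampling satisfying assignments under such
conditions goes back to Moitra \cite{Moitra} and to Guo, Jerrum, and Liu
\cite{GJL}. Its symmetric case is now understood. If $p_a\le p$ and $G$ has maximum
degree $d$, then Liu, Wang, Yin, Zhang, and Zhou \cite{LWYZZ} count and sample when
$4\mathrm e\,p(d+1)^2\le1$, which is optimal up to the constant \cite{BGGGS}. For
the asymmetric case, Jain, Mizgerd, and Pham \cite{JMP} give polynomial-time
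algorithms under the condition
\begin{equation}\label{eq:square}
p_a\le c\,x_a\prod_{b:\ 1\le\operatorname{dist}_G(a,b)\le2}(1-x_b)\qquad(a\in\cC),
\end{equation}
where $c$ is a small constant. Achlioptas \cite{Ach} independently does so when the
local parameters are bounded.

Passing from $G$ to its square is a serious restriction. Each $N[a]$ is a clique in
$G^2$, so \eqref{eq:square} forces
\begin{equation}\label{eq:obstacle}
\sum_{b\in N[a]}p_b\le c\qquad(a\in\cC),
\end{equation}
however small $p_a$ may be. The main use of \eqref{eq:LLL} is to avoid this
requirement: an unlikely constraint is allowed to have a heavy neighborhood. Two
standard examples are \emph{acyclic edge colorings}, which are proper edge colorings
with no two-colored cycle, and \emph{nonrepetitive colorings}, which are vertex
colorings in which no path reads the same sequence of colors on its first and second
halves. For graphs of maximum degree $\Delta$, the LLL shows that $O(\Delta)$ and
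$O(\Delta^2)$ colors suffice, respectively \cite{AMR,AGHR}. In contrast,
\eqref{eq:obstacle} asks for a number of colors proportional to the length of the
longest cycle or path under consideration, which is unbounded even when $\Delta=3$.

\subsection{Our results}

We keep the graph $G$ and take a root of the probabilities instead. For
$\cD\subseteq\cC$, let $\Good(\cD)$ be the set of assignments that satisfy $\cD$,
let $Z_\cD=\nu(\Good(\cD))$, and let $\mu_\cD=\nu(\,\cdot\mid\Good(\cD))$. An
\emph{approximate sampler} takes $\eps>0$ and returns an assignment whose law is
within $\eps$ of $\mu_\cC$ in total variation.

\begin{theorem}\label{thm:main}
Let $c=1/400$, let $x\in(0,1)^\cC$, and put $y_a=c\,x_a\prod_{b\in N(a)}(1-x_b)$.
Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] $(2^{k_a}p_a)^{1/2}\le y_a$ for every $a\in\cC$;
\item[(ii)] $k_a^2\,p_a^{1/3}\le y_a$ for every $a\in\cC$.
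\end{enumerate}
Then there is an FPRAS for $Z_\cC$, and an approximate sampler for $\mu_\cC$ that
runs in polynomial expected time and always returns a satisfying assignment.
\end{theorem}

\begin{remark}
The sets $\vbl(a)$ are given explicitly, and we have oracles that test a constraint
and sample a variable. In case (ii), the vector $x$ is part of the input. Running
times are polynomial in the input size $I$ and $1/\eps$, with an absolute constant
as the exponent.
\end{remark}

Condition (i) suits large domains or bounded arity. In coloring problems, the factor
$2^{k_a}$ typically costs a constant factor in the number of colors. Unless
$\mathrm{NP}=\mathrm{RP}$, the exponent $1/2$ cannot be increased, and $c$ cannot be
replaced by $300$. Indeed, the hard-core model with fugacity $20/d$ on $d$-regular
graphs has no FPRAS for any $d\ge3$ \cite{SS}. It is an instance with $k_a=2$ and
$p_a\le(20/d)^2$, and $x_a=1/(2d)$ gives $y_a\ge c/(2\mathrm ed)$.

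Condition (ii) suits arbitrary domains. For example, for each $0<\gamma<1/3$ there
is $c_\gamma>0$ such that (ii) covers every CNF formula, with clauses of any
lengths, in which
\[
\sum_{a\ni v}2^{-(1/3-\gamma)k_a}\le c_\gamma\qquad(v\in V).
\]
To see this, take $x_a=\frac{\gamma}{4c_\gamma}2^{-(1/3-\gamma)k_a}$, so that
$\prod_{b\in N(a)}(1-x_b)\ge(1-\gamma/4)^{k_a}\ge2^{-\gamma k_a/2}$.

For the two coloring problems above, we do not even lose a square root.

\begin{theorem}\label{thm:color}
There is an absolute constant $C$ with the following property. Let $H$ be a simple
graph of maximum degree $\Delta\ge2$, and consider either
\begin{enumerate}
\item[(a)] the acyclic edge colorings of $H$ with $q\ge C\Delta$ colors, or
\item[(b)] the nonrepetitive colorings of $H$ with $q\ge C\Delta^2$ colors.
\end{enumerate}
In time $(|H|/\eps)^{O(\log\Delta)}(\log q)^{O(1)}$, one can sample within total
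variation distance $\eps$ of the uniform distribution on these colorings, and
estimate their number to relative error $\eps$ with probability at least $3/4$.
\end{theorem}

Mere existence requires $\Delta$ colors in (a), and can require
$\Omega(\Delta^2/\log\Delta)$ colors in (b) \cite{AGHR}.

Theorems~\ref{thm:main}(i) and~\ref{thm:color} follow from one criterion. A
\emph{crossover} of two assignments $\sigma,\tau$ is an assignment that agrees at
each variable with $\sigma$ or with $\tau$. A constraint is \emph{active} for
$(\sigma,\tau)$ if some crossover violates it. An \emph{induced path} is a sequence
$P=(a_1,\dots,a_r)$ of $r\ge0$ distinct constraints in which $a_i$ and $a_j$ are
adjacent exactly when $|i-j|=1$. Let $\widehat p(P)$ be the probability under
$\nu\otimes\nu$ that every member of $P$ is active. Call $\xi\in[0,1)^\cC$ a
\emph{certificate} if \eqref{eq:LLL} holds with $\xi$ in place of $x$, and
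$\sum_{a\ni v}\xi_a\le1/2$ for every $v$. Given a certificate, set
\[
\kappa(U)=\prod_{b\text{ meets }U}(1-\xi_b)^{-1},\qquad \kappa(P)=\kappa(\vbl(P)).
\]

\begin{theorem}\label{thm:perc}
Suppose that $\cC$ has a certificate, that activity can be tested in polynomial
time, and that we are given a number
\[
\Gamma\ge\sum_{P\text{ induced path}}\widehat p(P)\,\kappa(P)^3 .
\]
Then the conclusion of Theorem~\ref{thm:main} holds, with running times polynomial
in $I$, $1/\eps$, and $\Gamma$.
\end{theorem}

We expect that $p_a^{1/2}\le y_a$ is sufficient in all cases, but we do not prove
this. In particular, our results do not contain those of \cite{Ach,JMP,LWYZZ}, which
are stronger for symmetric instances over small domains.

\medskip
\noindent\textbf{Related work.}
We add constraints one at a time, as Wang and Yin \cite{WY} do. For symmetric atomic
instances, their hypothesis amounts to $\widehat p(a)\,d^2\lesssim1$. Bounding
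convergence by the energy of a flow, and slowing the exits from the target states,
are taken from \cite{JMP}. Exchanging components between two independent samples
goes back to van den Berg \cite{vdB} and to the path encoding of Jerrum and Sinclair
\cite{JS}. He, Li, and Yang \cite{HLY} and Galanis and \v Stefankovi\v c \cite{GS}
recently used such exchanges to prove Poincar\'e inequalities. Our order of exchange
adapts the path argument of Gy\'arf\'as \cite{Gya}. Following a disagreement
backwards in time through violated constraints is in the spirit of Hermon, Sly, and
Zhang \cite{HSZ}.

\subsection{Proof overview}

The algorithms of \cite{Ach,JMP,LWYZZ} rest on a signed expansion in which all
constraints within distance two of a violated one are deleted. The bound on the cost
of this deletion is exponential in their total probability, which leads to
\eqref{eq:square}. We use no signed expansion, and never delete more than a first
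neighborhood.

\subsubsection{The square root}
Take two independent solutions $X,Y$, and turn $X$ into $Y$ by exchanging their
values one variable at a time. Only active constraints can be violated on the way.
Exchanges do not alter the set of active constraints, so the route can be decoded
from any intermediate pair. A component of active constraints may be very large,
since one rare event can activate many overlapping constraints. However, the
exchanges can be ordered so that, at every moment, all violated constraints lie in
the closed neighborhood of a single induced path of active constraints. We call this
path the \emph{window}. Our Markov chain stores a window and ignores the constraints
that meet it. Alternate members of an induced path are independent, and this is the
source of the square root.

\subsubsection{The cube root}
Over small domains, there may be too many crossovers. In this case, we start from
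the chain that resamples one variable and repairs the result by Moser--Tardos. To
make it reversible, we sometimes first run Moser--Tardos backwards. We couple two
copies of this chain. A disagreement spreads only through three sequences of
constraints: the backward run, and one for each copy. When densities are measured in
$L^3$, each constraint $a$ in these sequences contributes a factor $p_a^{1/3}$. The
delicate point is the choice of the allowed moves, because a rejected move must
never depend on a constraint that is rarer than the move itself. The chain is used
only in the analysis. The algorithm just resamples a random small connected block,
and keeps the result if it is a solution.

\section{Preliminaries}

The following is the standard inductive estimate in the proof of the LLL; see
\cite[Theorem~2.1]{HSS}. If $\xi$ is a certificate, then
\begin{equation}\label{eq:ratio}
Z_\cD\ge(1-\xi_a)Z_{\cD\setminus\{a\}}>0\qquad(a\in\cD\subseteq\cC).
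\end{equation}
Hence deleting constraints of total $\xi$-weight at most $\eps$ multiplies $Z_\cC$
by at most $1/(1-\eps)$, and moves $\mu_\cC$ by at most $\eps$ in total variation.
Deleting the constraints that meet $U$ shows that, for $z\in\Omega_U$,
\begin{equation}\label{eq:local}
\nu\{\sigma:\ \sigma_U=z,\ \sigma\text{ satisfies every }b\in\cD
\text{ that does not meet }U\}\le\nu_U(z)\,\kappa(U)\,Z_\cD .
\end{equation}
In particular, $\mu_\cD(\sigma_U=z)\le\kappa(U)\nu_U(z)$. Note also that
$\kappa(U\cup\{v\})\le2\kappa(U)$.

In the setting of Theorem~\ref{thm:main}, put $\eta=1/144$ and
$s_a=\sum_{b\in N[a]}x_b$.

\begin{lemma}\label{lem:param}
For every $a\in\cC$ and $v\in V$,
\[
y_a\le\eta x_a\mathrm e^{-s_a},\qquad
\prod_{b\in N[a]}(1-y_b)\ge\mathrm e^{-2\eta s_a},\qquad
\sum_{b\ni v}x_b\mathrm e^{-s_b/2}\le1 .
\]
Under either \textup{(i)} or \textup{(ii)}, the vector $\xi_a=p_a/y_a$ is a
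certificate, and $\xi_a\le y_a$.
\end{lemma}

\begin{proof}
The first bound holds because $\mathrm ec\le\eta$. The second follows from
$y_b\le\eta x_b$. For the third, let $s=\sum_{b\ni v}x_b$. Then $s_b\ge s$ for
$b\ni v$, and $s\mathrm e^{-s/2}\le1$. Both hypotheses give $p_a\le y_a^2$, so
$\xi_a\le y_a$ and $\sum_{a\ni v}\xi_a\le\eta$. Finally,
$\xi_a\prod_{b\in N(a)}(1-\xi_b)\ge\xi_a\mathrm e^{-2\eta s_a}\ge\xi_ay_a=p_a$.
\end{proof}

Both algorithms reduce to forgetting a warm start. A \emph{$\delta$-refresher} for
$\cD$ is a randomized map $R$ from $\Good(\cD)$ to $\Good(\cD)\cup\{\text{fail}\}$
such that
\[
\norm{(\phi\mu_\cD)R-\mu_\cD(\phi)\,\mu_\cD}_1\le\delta
\qquad\text{for every }\phi:\Good(\cD)\to[0,1].
\]
Here $\phi\mu_\cD$ is the measure with density $\phi$, and $\norm\cdot_1$ is the
$\ell^1$ norm.

\begin{lemma}\label{lem:refresh}
Suppose that $\cC$ has a certificate, and that every $\cD\subseteq\cC$ has a
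$\delta$-refresher computable in time polynomial in $I$, $1/\delta$, and a parameter
$\Gamma$. Then the conclusion of Theorem~\ref{thm:main} holds, with running times
polynomial in $I$, $1/\eps$, and $\Gamma$.
\end{lemma}

\begin{proof}
List the constraints as $a_1,\dots,a_m$, and let $\cC_i=\{a_1,\dots,a_i\}$. Start
from $\sigma\sim\nu$. In stage $i$, apply the refresher for $\cC_{i-1}$ for as long
as $\sigma$ violates $a_i$. Fail if a call fails or if $t$ calls do not suffice.

Consider the ideal run in which each call returns an independent sample from
$\mu_{\cC_{i-1}}$. The input to the $j$th call of stage $i$, on the event that this
call is made, has distribution $\phi\mu_{\cC_{i-1}}$ with $0\le\phi\le1$. A
successful stage ends with law $\mu_{\cC_i}$, and by \eqref{eq:ratio} a stage fails
with probability at most $2^{-t}$. Now replace the ideal calls by real ones, from
the last to the first. Each replacement changes the law of the output by at most
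$\delta$. The total error is at most $m2^{-t}+mt\delta$, which is at most $\eps$ for
suitable $t=O(\log(2m/\eps))$ and $\delta$. On failure, we return a solution found
by the Moser--Tardos algorithm, which needs at most $\sum_a\xi_a/(1-\xi_a)\le m$
resamplings in expectation \cite{MT}.

For counting, write $Z_\cC=\prod_i\mu_{\cC_{i-1}}(a_i\text{ is satisfied})$. Each
factor is at least $1/2$, so polynomially many approximate samples estimate it to
relative error $\eps/(2m)$ with probability at least $1-1/(4m)$.
\end{proof}

For a kernel $K$ that is reversible with respect to $\pi$, let
$\cE_K(f)=\frac12\sum_{S,S'}\pi(S)K(S,S')(f(S)-f(S'))^2$. If $K$ is lazy, its
eigenvalues lie in $[0,1]$. Since $(1-\lambda)\lambda^{2N}\le1/(2N)$ on this
interval,
\begin{equation}\label{eq:smooth}
\cE_K(K^Nf)\le\frac1{2N}\qquad(\norm f_\infty\le1).
\end{equation}

\section{The window chain}

Assume the hypotheses of Theorem~\ref{thm:perc}. Fix $\cD\subseteq\cC$ and
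$0<\delta\le1$, and write $Z=Z_\cD$, $\mu=\mu_\cD$, $J=n+|\cD|$, and
$\beta=\delta/(8\Gamma)$. We abbreviate $\nu_U(z)$ to $\nu(z)$.

\subsection{The state space}

A \emph{state} is a triple $(P,\sigma,z)$ in which
\begin{itemize}
\item $P$ is an induced path in $\cD$, called the window;
\item $\sigma\in\Omega$ satisfies every constraint of $\cD$ that does not meet
$\vbl(P)$;
\item $z\in\Omega_{\vbl(P)}$, and every member of $P$ is active for
$(\sigma_{\vbl(P)},z)$.
\end{itemize}
Its weight is $\nu(\sigma)/Z$ if $P$ is empty, and $\beta\nu(\sigma)\nu(z)/Z$
otherwise. We identify the states that have an empty window with $\Good(\cD)$, so
their weights are given by $\mu$. By \eqref{eq:local}, the states with a given
nonempty window $P$ have total weight at most $\beta\widehat p(P)\kappa(P)$. The
total weight $W$ and the normalized weight $\pi$ therefore satisfy
\begin{equation}\label{eq:mass}
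1\le W\le1+\beta\Gamma\le2,\qquad\norm{\pi-\mu}_1\le2\beta\Gamma=\delta/4 .
\end{equation}

\subsection{Transitions}

The kernel $K$ holds with probability $1/2$. Otherwise, it picks one of the $J$
elements of $V\sqcup\cD$ uniformly and makes the following proposal.
\begin{enumerate}
\item For a variable $v\notin\vbl(P)$, \emph{redraw} $\sigma_v$ from $\nu_v$.
\item For a variable $v\in\vbl(P)$, \emph{exchange} $\sigma_v$ and $z_v$.
\item For the last constraint of $P$, \emph{delete} it and restrict $z$ to the
remaining window.
\item For any other constraint, \emph{append} it to $P$ and extend $z$ by
independent samples. If $P$ is empty, do this with probability $\beta$ and hold
otherwise.
\end{enumerate}
A proposal is accepted if and only if it is a state.

Let $e$ be a transition between two distinct states, and let $P_e$ be the longer of
their windows. Let $U_e=\vbl(P_e)$, with the variable $v$ added if $e$ redraws $v$.
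Let $z_e\in\Omega_{U_e}$ consist of the $z$-component of the state with the longer
window (the initial state if the windows are equal), together with the new value of
$v$ in the case of a redraw. If $\sigma$ is the assignment before the move, then the
weight of the initial state times the transition probability is
\begin{equation}\label{eq:cap}
\operatorname{cap}(e)=\frac{\beta_e\,\nu(\sigma)\nu(z_e)}{2JZ},
\end{equation}
where $\beta_e=1$ if $P_e$ is empty and $\beta_e=\beta$ otherwise. Since $\nu$ is a
product measure, this expression is the same for $e$ and its reverse. Thus $K$ is
reversible with respect to $\pi$.

\section{Analysis of the window chain}

\subsection{The order of exchanges}

We consider sequences of three kinds of operations: swap a variable, append a
constraint to the window, and delete the last constraint of the window.

\begin{lemma}\label{lem:schedule}
For every $\cA\subseteq\cD$, there is a sequence of at most $T=n+2m$ operations that
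starts and ends with an empty window, swaps every variable exactly once, and has the
following properties at all times. The window $P$ is an induced path in $\cA$. Every
member of $\cA\setminus N[P]$ has had either all or none of its variables swapped.
\end{lemma}

\begin{proof}
We define a procedure $\Visit(\cK,b)$. It is called when the current window $P$ is
such that $\cK$ is a component of $G[\cA\setminus N[P]]$, $b\in\cA\cap N[\cK]$, and
$Pb$ is an induced path. Let $\cK_1,\dots,\cK_r$ be the components of
$G[\cK\setminus N[b]]$. Since $\cK$ is connected and intersects $N[b]$, each $\cK_i$
has a neighbor $b_i\in\cK\cap N[b]$. The procedure appends $b$, swaps the variables
of $\cK$ that belong to no $\cK_i$, calls $\Visit(\cK_i,b_i)$ for $i=1,\dots,r$, and
deletes $b$.

These calls are legitimate. The set $\cK_i$ is a component of
$G[\cA\setminus N[Pb]]$. We have $b_i\ne b$ because $b$ has no neighbor in $\cK_i$,
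and $b_i\notin N[P]$ because $b_i\in\cK$. Hence $Pbb_i$ is an induced path. Distinct
components have disjoint sets of variables, so by induction $\Visit(\cK,b)$ swaps
each variable of $\cK$ once and swaps nothing else.

The full sequence swaps the variables outside $\vbl(\cA)$, and then calls
$\Visit(\cK,b)$ for each component $\cK$ of $G[\cA]$, with any $b\in\cK$. The sets
$\cK\cap N[b]$, taken over all calls, are nonempty and partition $\cA$. So there are
at most $m$ calls. If $a\in\cA$ is partly swapped, then the call with
$a\in\cK\cap N[b]$ is in progress, since all variables of $a$ are swapped during
that call. Hence $b$ is in the window, and $a\in N[P]$.
\end{proof}

\subsection{The flow}

Fix one such sequence for each $\cA$. Given $X,Y\in\Good(\cD)$, let $\cA$ be the set
of constraints in $\cD$ that are active for $(X,Y)$. Start from
$(\sigma,\tau)=(X,Y)$ and follow the sequence for $\cA$, where swapping $v$
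exchanges $\sigma_v$ and $\tau_v$.

The pair $(\sigma,\tau)$ always has the same crossovers as $(X,Y)$, so its set of
active constraints is always $\cA$. Moreover, both $\sigma$ and $\tau$ satisfy every
constraint of $\cD\setminus N[P]$. For an inactive constraint this holds by
definition. On an active one, $\sigma$ and $\tau$ agree with $X$ and $Y$ in some
order, by Lemma~\ref{lem:schedule}. Therefore $(P,\sigma,\tau_{\vbl(P)})$ is always
a state, and each operation either leaves this state unchanged or is a transition of
$K$. We obtain a route from $X$ to $Y$. Let $\varphi(e)$ be the expected number of
times that the route uses the transition $e$, when $X$ and $Y$ are independent
samples from $\mu$.

\begin{lemma}\label{lem:energy}
We have $\sum_e\varphi(e)^2/\operatorname{cap}(e)\le4JT^2\Gamma/\beta$.
\end{lemma}

\begin{proof}
Suppose that operation number $i$ uses $e$, and let $(\sigma,\tau)$ be the pair just
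before it. The pair determines $\cA$ and hence the sequence of operations, so
$(i,\sigma,\tau)$ determines $(X,Y)$. Also
$\mu(X)\mu(Y)=\nu(\sigma)\nu(\tau)/Z^2$. The transition $e$ determines $\sigma$. The
assignment $\tau$ equals $z_e$ on $U_e$ and satisfies every constraint of $\cD$ that
does not meet $U_e$. Summing over $i$ and $\tau$, and using \eqref{eq:local} and
\eqref{eq:cap}, we get
\[
\varphi(e)\le\frac{T\nu(\sigma)\nu(z_e)\kappa(U_e)}{Z}
\le\frac{4JT}{\beta}\,\kappa(P_e)\operatorname{cap}(e).
\]
A route uses a transition with $P_e=P$ only if every member of $P$ is active for
$(X,Y)$. By \eqref{eq:local}, applied to both $X$ and $Y$, this has probability at
most $\kappa(P)^2\widehat p(P)$. Hence
$\sum_e\varphi(e)\kappa(P_e)\le T\sum_P\kappa(P)^3\widehat p(P)\le T\Gamma$, and the
lemma follows.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
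Let $\phi:\Good(\cD)\to[0,1]$ and $\zeta=\phi\mu-\mu(\phi)\mu$. For a function $f$
on states, write $\nabla_ef$ for its increment along $e$. We have
$\sum_e\operatorname{cap}(e)(\nabla_ef)^2=2W\cE_K(f)\le4\cE_K(f)$. By
Cauchy--Schwarz and Lemma~\ref{lem:energy},
\[
|\zeta(f)|=\bigl|\mathbb E\,\phi(X)(f(X)-f(Y))\bigr|
\le\sum_e\varphi(e)|\nabla_ef|\le4T\sqrt{J\Gamma\,\cE_K(f)/\beta}.
\]
Together with \eqref{eq:smooth}, this gives
$\norm{\zeta K^N}_1\le4T\sqrt{J\Gamma/(2\beta N)}$, which is at most $\delta/2$ for
$N=\lceil32JT^2\Gamma/(\beta\delta^2)\rceil$. By \eqref{eq:mass} and stationarity,
$\norm{\mu K^N-\mu}_1\le2\norm{\mu-\pi}_1\le\delta/2$. So we obtain a
$\delta$-refresher by running $K$ for $N$ steps and failing if the final window is
nonempty. Lemma~\ref{lem:refresh} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Use the certificate of Lemma~\ref{lem:param}. Since $\xi_a\le2^{-k_a}$, we may
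delete all constraints with $2^{k_a}>10m/\eps$, at the cost of an error at most
$\eps/9$. (If the final sample violates one of them, we replace it by a
Moser--Tardos solution.) Activity can then be tested by listing the crossovers.

For each fixed choice of which variables to take from which assignment, the
crossover of two independent samples from $\nu$ has law $\nu$. So $a$ is active with
probability at most $2^{k_a}p_a\le y_a^2$. The members of an induced path $P$ in odd
positions have disjoint sets of variables, and so do those in even positions. Taking
the geometric mean of the two resulting bounds gives
$\widehat p(P)\le\prod_{a\in P}y_a$. By Lemma~\ref{lem:param},
$\kappa(P)\le\prod_{a\in P}\mathrm e^{2\eta s_a}$, and hence
\[
\widehat p(P)\kappa(P)^3\le\prod_{a\in P}\eta x_a\mathrm e^{-s_a/2}.
\]
By induction on $r$, the sum of the right side over all paths that start at $a$ and
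have at most $r$ members is at most
$\eta x_a\mathrm e^{-s_a/2}(1+s_a)\le x_a$. Thus Theorem~\ref{thm:perc} applies with
$\Gamma=1+m$.
\end{proof}

\section{Acyclic and nonrepetitive colorings}

In this section, every variable is uniform on $[q]$. A constraint $a$ is a partition
of $\vbl(a)$ into classes of size at least two, and it is violated if every class is
monochromatic. It is active for $(\sigma,\tau)$ exactly when
$\bigcap_{v\in S}\{\sigma_v,\tau_v\}\neq\emptyset$ for each class $S$, which is easy
to test.

For an induced path $P$, let $k(P)=|\vbl(P)|$. Join two variables if they lie in a
common class of a member of $P$, and let the \emph{rank} $\rho(P)$ be the number of
edges in a spanning forest of this graph. There are no isolated vertices, so
$\rho(P)\ge k(P)/2$. A variable lies in at most two members of $P$, so
$\sum_{a\in P}k_a\le2k(P)$.

\begin{lemma}\label{lem:equality}
Let $A,D\ge1$. Suppose that, for all $v,k,\rho$, at most $A^kD^\rho$ induced paths
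$P=(a_1,\dots,a_r)$ have $a_1\ni v$, $k(P)=k$, and $\rho(P)=\rho$. If
$q\ge(400A)^2D$, then $\xi_a=2^{k_a}p_a$ is a certificate, we may take $\Gamma=1+n$
in Theorem~\ref{thm:perc}, and $\sum_{a:\,k_a>L}\xi_a\le n\,32^{-L}$.
\end{lemma}

\begin{proof}
For every $v$,
\begin{equation}\label{eq:eqsum}
\sum_{P:\ a_1\ni v}64^{k(P)}q^{-\rho(P)}\le\sum_{k\ge2}k\,(64A)^k(D/q)^{k/2}
\le\frac12 .
\end{equation}
Paths with one member satisfy $p_a=q^{-\rho(a)}$, so
$\sum_{a\ni v}32^{k_a}\xi_a\le1/2$. This gives the last assertion. It also gives
$\prod_{b\in N(a)}(1-\xi_b)\ge2^{-k_a}$, so $\xi$ is a certificate.

There are at most $4^{k(P)}$ ways to choose, for each member of $P$, which of its
variables to take from $\sigma$ and which from $\tau$. For a fixed choice, violating
every member imposes equalities among the independent values $\sigma_v,\tau_v$. A
spanning forest on the variables lifts to a forest of such equalities. Hence
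$\widehat p(P)\le4^{k(P)}q^{-\rho(P)}$. Since $\kappa(P)^3\le8^{k(P)}$, the bound on
$\Gamma$ follows from \eqref{eq:eqsum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
We verify the hypothesis of Lemma~\ref{lem:equality} with an absolute constant $A$,
and with $D=2\Delta$ in (a) and $D=\Delta^2$ in (b). The theorem then follows. We
delete the constraints with more than $L=O(\log(n/\eps))$ variables, list the
remaining $n\Delta^{O(L)}$ constraints, and apply Theorem~\ref{thm:perc}.

Let $P=(a_1,\dots,a_r)$ with $a_1\ni v$. Put $O_1=\{v\}$ and $O_i=\vbl(a_{i-1})$ for
$i>1$. Call a variable of $a_i$ \emph{old} if it lies in $O_i$, and \emph{new}
otherwise. Each $a_i$ has an old variable. Since $P$ is induced, a new variable lies
in no earlier member. Let $\rho_i$ be the increase in rank caused by $a_i$. It
suffices to describe $a_i$, given the earlier members, by $O(|O_i|+k_{a_i})$ bits
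and at most $\rho_i$ symbols from an alphabet of size $D$. In total, this uses
$O(k(P))$ bits and at most $\rho(P)$ symbols. We always spend bits on $k_{a_i}$ and
on the set of old variables.

\smallskip
(a) The variables are the edges of $H$. A constraint is either a pair of incident
edges, forming one class, or an even cycle, whose classes are its two perfect
matchings. Suppose that $a_i$ has $j$ new edges. If $a_i$ is a pair, then $j\le1$
and $\rho_i\ge j$, and one symbol describes the new edge if there is one.

If $a_i$ is a cycle, then at most one of its classes has no old edge, so
$\rho_i\ge j-1$. Use bits to name an oriented old edge, and to say which positions
around the cycle hold old edges. Now walk around the cycle. An old edge is
determined, since it is the only old edge at the current vertex other than the edge
just traversed. A new edge is described by one symbol. The last new edge needs no
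symbol, because it ends at an endpoint of an old edge, which we can name with
$O(|O_i|)$ bits. So we use $\max(j-1,0)\le\rho_i$ symbols.

\smallskip
(b) The variables are the vertices of $H$. A path $v_1\dots v_{2\ell}$ in $H$ gives
the constraint whose classes are the pairs $\{v_j,v_{j+\ell}\}$. Paths with the same
set of pairs give a single constraint, for which we fix one such path. If no pair of
$a_i$ has two old vertices, then $\rho_i=\ell$. In this case, we use bits to name an
old vertex and its position, and $\ell$ symbols to trace the $2\ell-1$ edges of the
path.

Otherwise, we use bits to name one pair of old vertices, and then reveal the other
pairs one at a time. Let $F$ be the multigraph formed by the pairs of
$a_1,\dots,a_{i-1}$ and the pairs revealed so far. Call an unrevealed pair of $a_i$
\emph{forced} if its ends are connected in $F$. The pairs of $P$ form a multigraph
of maximum degree at most two, so a forced pair consists of the two ends of a path
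component of $F$. The pairs that are forced at the start are therefore determined by
the subset of $O_i$ that they cover. After that, revealing a pair can force at most
one more, namely the two ends of its component, and one bit says whether it does. We
reveal forced pairs as soon as they arise.

To find the remaining pairs, we scan the revealed pairs in the order in which they
were revealed. The pair with index $j$ has at most two neighbors, with indices
$j\pm1$. For each neighbor in turn, one bit says whether it exists and is still
unrevealed. If so, one symbol describes it, since its two vertices are adjacent to
the two vertices of the current pair. This search reaches every pair. A pair
described by a symbol is not forced, so it increases the rank by one. Hence we use
at most $\rho_i$ symbols.
\end{proof}

\section{A reversible Moser--Tardos chain}\label{sec:MT}

For the rest of the paper, assume condition (ii). Fix $\cD\subseteq\cC$ and write
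$\mu=\mu_\cD$. Number the constraints of $\cD$ as $1,2,\dots$ so that
$p_1\ge p_2\ge\cdots$. For a word $h=h_1\dots h_s$ in the alphabet $\cD$, put
\[
p(h)=\prod_ip_{h_i},\qquad w(h)=\prod_i4y_{h_i}.
\]
Let $\max h$ be the largest letter of $h$, or $0$ if $h$ is empty, and let
$h^{\le j}$ be the longest prefix of $h$ whose letters are all at most $j$. A word is
\emph{connected to $v$} if it is empty, or if its letters form a connected set in
$G$ and one of them contains $v$.

\subsection{Transitions}

We run the Moser--Tardos algorithm by always resampling the least violated
constraint. It terminates almost surely from a sample of $\nu$ \cite{MT}, and
therefore from every assignment. Let $E_a$ and $E_v$ be the kernels that resample
$\vbl(a)$ and $v$. Let $F_a$ be multiplication by the indicator that $a$ is the
least violated constraint. All these operators are self-adjoint on $L^2(\nu)$. The
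kernel
\[
A_h=F_{h_1}E_{h_1}\cdots F_{h_s}E_{h_s}\mathbf 1_{\Good(\cD)}
\]
describes the runs whose sequence of resampled constraints is $h$. We call $h$ a
\emph{history} if $A_h\ne0$. For histories $g$ and $h$, define a kernel on
$\Good(\cD)$ by
\[
M_{v,g,h}=A_g^*E_vA_h .
\]
Its adjoint is $M_{v,h,g}$. Call $(v,g,h)$ \emph{admissible} if the word
$g^{\le j}h^{\le j}$ is connected to $v$ for every $j$. This condition is symmetric
in $g$ and $h$.

These kernels describe the following \emph{attempt} $(v,g)$, where $g=g_1\dots g_r$
is a history. Start from a solution. Resample $g_r,\dots,g_1$ in this order, and
abort unless each of them is the least violated constraint just after it is
resampled. Then resample $v$ and run Moser--Tardos, obtaining a history $h$.
\emph{Accept} the result if $(v,g,h)$ is admissible. If the attempt aborts or is not
accepted, keep the initial solution. An attempt aborts unless the fresh values for
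each $g_i$ violate $g_i$. By this observation and adjointness,
\begin{equation}\label{eq:rows}
M_{v,g,h}\mathbf 1\le p(g),\qquad \mu M_{v,g,h}\le p(h)\,\mu .
\end{equation}

The chain runs in continuous time, and makes every attempt at rate one. Its
generator is
\[
\cL=\sum_v(Q_v-q_v),\qquad
Q_v=\sum_{g,h:\ (v,g,h)\text{ admissible}}M_{v,g,h},\qquad q_v=Q_v\mathbf 1 .
\]
Each $Q_v$ is self-adjoint, so $\cL$ is reversible with respect to $\mu$. The sums
converge by \eqref{eq:rows} and Lemma~\ref{lem:count} below.

\begin{lemma}\label{lem:prefix}
Suppose that $M_{v,g,h}\ne0$, and let $j=\max g$. Then $(v,g,h)$ is admissible if
and only if $g^{\le i}h^{\le i}$ is connected to $v$ for all $i\le j$. In
particular, an attempt with $g$ empty is always accepted, so $q_v\ge1$.
\end{lemma}

\begin{proof}
Each letter of $h$ is satisfied before the attempt, and is violated when its turn
comes. So it contains $v$, or shares a variable with $g$ or with an earlier letter
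of $h$. For $i\ge j$ we have $g^{\le i}=g$, and $h^{\le i}$ extends $h^{\le j}$.
Hence connectedness for $j$ implies connectedness for $i$.
\end{proof}

\subsection{Counting histories}

A position in a word is a \emph{source} if its letter shares no variable with any
earlier letter. A word is \emph{sorted} if, in each of its suffixes, the first letter
is the least among the letters at the sources of that suffix. Increasing words are
sorted. Histories are also sorted: at any time in a run, the letter at a source of
the remaining suffix is violated, because its variables do not change before its
turn.

\begin{lemma}\label{lem:count}
For every $v$, the sum of $w(ghh')$ over all triples of sorted words $g,h,h'$ such
that $ghh'$ is nonempty and connected to $v$ is at most $1/6$.
\end{lemma}

\begin{proof}
Take such a triple with $N$ letters in total, and label its positions by $[N]$ in
any of the $N!$ ways. This gives a map $\mathbf a:[N]\to\cD$. Let $G_{\mathbf a}$ be
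the graph on $[N]$ in which $i\neq j$ are adjacent if
$\mathbf a_i\in N[\mathbf a_j]$. It is connected, and the order of the word $ghh'$
orients it acyclically. We also record which of the three words contains each label.
These data determine the labeled triple, since each sorted word is recovered by
repeatedly removing the source with the least letter.

The numbers of acyclic orientations and of forests in a graph are the values of its
Tutte polynomial at $(2,0)$ and $(2,1)$ \cite{Sta}, so the former is at most the
latter. A connected graph on $N$ vertices with $t$ spanning trees has at most $2^Nt$
forests. Write $t(G_{\mathbf a})$ for the number of spanning trees. The sum in the
lemma is therefore at most $\sum_{b\ni v}T_b$, where
\[
T_b=\sum_{N\ge1}\frac1{(N-1)!}\sum_{\mathbf a:\ \mathbf a_1=b}t(G_{\mathbf a})
\prod_{i=1}^N24y_{\mathbf a_i}.
\]
Let $T_b^{(d)}$ be the contribution of the trees that have height less than $d$ when
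rooted at $1$. By the exponential formula,
$T_b^{(d+1)}=24y_b\exp\bigl(\sum_{a\in N[b]\cap\cD}T_a^{(d)}\bigr)$, with
$T_b^{(0)}=0$. Since $24y_b\le\frac16x_b\mathrm e^{-s_b}$, induction on $d$ gives
$T_b\le\frac16x_b\mathrm e^{-5s_b/6}$. The last bound in the display of
Lemma~\ref{lem:param} completes the proof.
\end{proof}

\subsection{The coupling}

We couple two copies of the chain by making the same attempts in both. The $i$th
resampling of an attempt takes its values, in both copies, from the same fresh
sample of $\nu$. The attempts that at least one copy accepts have finite total rate,
and the others have no effect. Call an attempt \emph{split} if at least one copy
accepts it, and the copies do not both accept it with the same history.

\begin{lemma}\label{lem:split}
To every split attempt $(v,g)$ we can assign sorted words $h,h'$ such that $ghh'$ is
nonempty and connected to $v$, the copies disagree on a variable of $ghh'$ before
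the attempt, and one of the following holds:
\begin{enumerate}
\item[(A)] the first copy accepts with history $h$, and the second with history
$h'$;
\item[(B)] one copy accepts with history $h$, the other does not accept, and $h'$ is
a single letter $b\le\max g$.
\end{enumerate}
\end{lemma}

\begin{proof}
As long as the copies have made the same resamplings, a constraint that is violated
in exactly one of them contains a variable on which they disagreed initially. If
neither copy aborts and their histories differ, consider the first position where
they differ, and let $b$ be the smaller of the letters there (or the only one, if
one history has ended). At that time, $b$ is violated in exactly one copy.

If both copies accept, then $b$ occurs in $h$ or $h'$. Both $gh$ and $gh'$ are
connected to $v$, so (A) holds.

Suppose that one copy accepts with history $h$, and the other obtains a history
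$\widetilde h$ and rejects it. By Lemma~\ref{lem:prefix},
$h^{\le j}\ne\widetilde h^{\le j}$ for $j=\max g$. Hence $b\le\max g$. Suppose
instead that the other copy aborts at $g_i$. The constraint $g_i$ has just received
the same values in both copies, so it is violated in both. Thus some $b<g_i$ is
violated in the aborting copy only. In both cases, $b$ was satisfied initially, so
it contains $v$ or shares a variable with $g$ or $h$. So (B) holds with $h'=b$.
\end{proof}

The \emph{label} $\lambda$ of a split attempt consists of $(v,g,h,h')$ and one of
three types: (A), or (B) together with the identity of the accepting copy. Write
$\vbl(\lambda)=\vbl(ghh')$, and let $J_\lambda$ be the rate kernel, on pairs of
solutions, of the split attempts with label $\lambda$.

For a nonnegative measure $\zeta$ on $\Good(\cD)$, let $\norm\zeta$ be the norm of
its density in $L^3(\mu)$. If a nonnegative kernel $M$ satisfies
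$M\mathbf 1\le\alpha$ and $\mu M\le\alpha'\mu$, then it has norm at most $\alpha$ on
$L^1$ densities and at most $\alpha'$ on $L^\infty$ densities. By interpolation,
\begin{equation}\label{eq:interp}
\norm{\zeta M}\le\alpha^{1/3}(\alpha')^{2/3}\norm\zeta .
\end{equation}
For a nonnegative measure $\zeta$ on pairs of solutions, let $\zeta^1,\zeta^2$ be its
marginals, and define
\[
\Phi(\zeta)=\inf\Bigl\{\sum_i\sqrt{\norm{\zeta_i^1}\,\norm{\zeta_i^2}}\ :\
\zeta=\sum_i\zeta_i\Bigr\},
\]
where the infimum is over finite sums of nonnegative measures. The functional $\Phi$
is monotone, positively homogeneous, and subadditive. It is at least the mass of
$\zeta$, and at most a constant depending on $\mu$ times this mass. So it is
continuous, and subadditivity extends to series and integrals. Suppose that the two
marginals of a kernel $J$ on pairs are dominated by one-copy kernels of norms
$\alpha_1$ and $\alpha_2$. Then applying $J$ to each $\zeta_i$ gives
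$\Phi(\zeta J)\le\sqrt{\alpha_1\alpha_2}\,\Phi(\zeta)$.

\begin{lemma}\label{lem:jump}
For every label $\lambda$, we have
$\Phi(\zeta J_\lambda)\le p(ghh')^{1/3}\,\Phi(\zeta)$.
\end{lemma}

\begin{proof}
By \eqref{eq:rows} and \eqref{eq:interp}, the kernel $M_{v,g,h}$ has norm at most
$p(g)^{1/3}p(h)^{2/3}$. In type (A), the marginals of $J_\lambda$ are dominated by
$M_{v,g,h}$ and $M_{v,g,h'}$, and the geometric mean of their norms is at most
$p(ghh')^{1/3}$. In type (B), they are dominated by $M_{v,g,h}$ and by $p(g)$ times
the identity. The geometric mean is then at most $p(g)^{2/3}p(h)^{1/3}$. Since
$b\le\max g$, the numbering of the constraints gives $p(g)\le p_b=p(h')$, and the
bound follows.
\end{proof}

\subsection{The spectral gap}

\begin{proposition}\label{prop:gap}
The spectral gap of $\cL$ is at least $1/2$. That is, for every
$f:\Good(\cD)\to\mathbb R$,
\begin{equation}\label{eq:poincare}
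\Var_\mu f\le\sum_{(v,g,h)\text{ admissible}}\ \sum_{\sigma,\sigma'}
\mu(\sigma)M_{v,g,h}(\sigma,\sigma')\bigl(f(\sigma)-f(\sigma')\bigr)^2 .
\end{equation}
\end{proposition}

\begin{proof}
Start the coupled process $(X_t,Y_t)$ from $\mu\otimes\mu$. Let $\zeta_u(t)$ be its
law at time $t$, restricted to the event that the copies disagree at the variable
$u$. Let $S_u(t)$ be the transition kernel of the coupled process, killed as soon as
either copy accepts an attempt of the form $(u,g)$. Each marginal of $S_u(t)$ is
dominated by $\exp(t(\cL-Q_u))$. This kernel is self-adjoint on $L^2(\mu)$, and its
row sums are at most $\mathrm e^{-t}$ because $q_u\ge1$. By \eqref{eq:interp},
$\Phi(\zeta S_u(t))\le\mathrm e^{-t}\Phi(\zeta)$.

Suppose that the copies disagree at $u$ at time $t$. Consider the last attempt, if
there is one, in which some copy resampled $u$ and then accepted. This attempt is
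split, since otherwise the copies would agree at $u$ from then on. Its label
$\lambda$ satisfies $u\in\vbl(\lambda)$, and no attempt $(u,g)$ is accepted after
it. By Lemma~\ref{lem:split},
\[
\zeta_u(t)\le(\mu\otimes\mu)S_u(t)+\int_0^t\sum_{\lambda:\ u\in\vbl(\lambda)}\
\sum_{u'\in\vbl(\lambda)}\zeta_{u'}(s)\,J_\lambda\,S_u(t-s)\,ds .
\]
Given $g,h,h'$, there are three types, and at most $|\vbl(ghh')|\le\prod_a2k_a$
choices for each of $v$ and $u'$. Here the product runs over the letters of $ghh'$,
with multiplicity. Condition (ii) says that $4k_a^2p_a^{1/3}\le4y_a$. Every word
$ghh'$ that occurs is nonempty and connected to $u$, so Lemma~\ref{lem:count} gives
\[
\sum_{\lambda:\ u\in\vbl(\lambda)}|\vbl(\lambda)|\,p(ghh')^{1/3}
\le3\sum_{g,h,h'}w(ghh')\le\frac12 .
\]
By Lemma~\ref{lem:jump}, the bounded function $\Psi(t)=\max_u\Phi(\zeta_u(t))$
therefore satisfies
\[
\Psi(t)\le\mathrm e^{-t}+\frac12\int_0^t\mathrm e^{-(t-s)}\Psi(s)\,ds .
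\]
Gr\"onwall's inequality yields $\Psi(t)\le\mathrm e^{-t/2}$, and so
$\mathbb P(X_t\ne Y_t)\le n\mathrm e^{-t/2}$.

Finally, let $f$ be a nonconstant function with $\cL f=-\gamma f$. Then
\[
\mathrm e^{-\gamma t}\,\mathbb E|f(X_0)-f(Y_0)|\le\mathbb E|f(X_t)-f(Y_t)|
\le2n\norm f_\infty\mathrm e^{-t/2}.
\]
The expectation on the left is positive, so $\gamma\ge1/2$.
\end{proof}

\section{The block algorithm}

We now compare $\cL$ with a chain that is easy to run. Fix $0<\theta<1$. A
\emph{block} is either a single variable, or the set $\vbl(S)$ for a nonempty
connected set $S\subseteq\cD$ with $w(S)=\prod_{a\in S}4y_a\ge\theta$. Writing $S$
as an increasing word and applying Lemma~\ref{lem:count} shows that there are at
most $n/(6\theta)$ such sets, and so at most $2n/\theta$ blocks. Since $4y_a\le1$,
these sets can be listed in polynomial time by adding one constraint at a time.

Let $K$ be the following kernel on $\Good(\cD)$. Hold with probability $1/2$.
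Otherwise, pick a uniformly random block, resample it from the product distribution,
and keep the result if it satisfies $\cD$. This kernel is reversible with respect to
$\mu$.

\begin{lemma}\label{lem:weak}
If $\norm f_\infty\le1$, then
$\Var_\mu f\le16n^2\theta^{-2}\cE_K(f)+8n\sqrt\theta$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:count}, the sum of $w(gh)$ over all admissible triples $(v,g,h)$
is at most $n+n/6\le2n$. So at most $2n/\theta$ triples have $w(gh)\ge\theta$. For
such a triple, $\{v\}\cup\vbl(gh)$ is a block. Dropping the factors $F_a$ shows that
$M_{v,g,h}$ is bounded entrywise by the kernel that resamples this block. Hence the
triple contributes at most $4\cdot(2n/\theta)\,\cE_K(f)$ to \eqref{eq:poincare}.

By \eqref{eq:rows} and $p_a\le y_a^3$, any other triple contributes at most
\[
4\min\{p(g),p(h)\}\le4p(gh)^{1/2}\le4w(gh)^{3/2}\le4\sqrt\theta\,w(gh).
\]
Summing the two kinds of contributions proves the lemma.
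\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\phi:\Good(\cD)\to[0,1]$ and $\norm f_\infty\le1$. By stationarity,
Cauchy--Schwarz, Lemma~\ref{lem:weak}, and \eqref{eq:smooth},
\[
\bigl|\bigl((\phi\mu)K^N-\mu(\phi)\mu\bigr)(f)\bigr|^2\le\Var_\mu(K^Nf)
\le\frac{8n^2}{\theta^2N}+8n\sqrt\theta .
\]
Take $\theta=(\delta^2/(16n))^2$ and $N=\lceil16n^2/(\theta\delta)^2\rceil$. The
right side is then at most $\delta^2$, so $K^N$ is a $\delta$-refresher for $\cD$,
computable in time polynomial in $I$ and $1/\delta$. Lemmas~\ref{lem:param}
and~\ref{lem:refresh} complete the proof.
\end{proof}

\end{document}
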